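# Convergence of formal solutions of functional equations at an attracting fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a germ of a holomorphic self-map of $(\mathbb C^d,0)$. We prove that all formal power series satisfying nontrivial analytic equations $F(x,y,y\circ f,\dots,y\circ f^n)=0$ converge if and only if $f$ is dominant and superattracting. This rests on a convergence condition of Malgrange type, valid for every attracting germ. The same condition shows that the formal and holomorphic classifications of finite attracting germs coincide in every dimension. We also prove that every generalized power series solution of a Mahler equation converges, that Artin approximation holds for Mahler systems in one variable and fails in two, and that irreducible formal invariant subvarieties of finite superattracting germs are analytic.

**Table of contents**

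1. Introduction
2. A condition of convergence for a power series satisfying an equation with an attracting germ
3. Germs for which all formal solutions converge
4. Convergence of formal conjugacies
5. Convergence of a generalized power series satisfying a Mahler equation
6. Approximation of formal solutions of Mahler systems
7. Functional equations of a more general form: invariant subvarieties

**Some notations**

$\mathcal O=\mathbb C\{x\}$ and $\hat{\mathcal O}=\mathbb C[[x]]$, where $x=(x_1,\dots,x_d)$, and $\mathfrak m$ is the maximal ideal of $\hat{\mathcal O}$.

$f:(\mathbb C^d,0)\to(\mathbb C^d,0)$ is a holomorphic germ with Jacobian matrix $f'$. It is *attracting* if the eigenvalues of $f'(0)$ have modulus less than 1, and *superattracting* if they are all zero. It is *dominant* if $\det f'\not\equiv0$, and *finite* if $0$ is isolated in $f^{-1}(0)$. Finite germs are dominant.

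$\sigma$ is the operator $y\mapsto y\circ f$. For $f=(x_1^\ell,\dots,x_d^\ell)$, $\ell\ge2$, it is the Mahler operator, denoted by $\mu$.

$\|v\|_r=\sum|v_\alpha|r^\alpha$ for $v=\sum v_\alpha x^\alpha$ and a polyradius $r$. The norm of a vector or matrix is the sum of the norms of its entries.

## 1. Introduction

A formal solution of a functional equation can often be computed term by term. Deciding whether it represents a function is harder. For analytic equations $F(x,y)=0$ the answer is known in any number of variables. A formal solution of one nontrivial equation in one unknown converges, and a formal solution of any system is an $\mathfrak m$-adic limit of convergent solutions (Artin [3]; see also [18]). We ask how much of this survives for equations
$$F(x,y,\sigma y,\dots,\sigma^ny)=0,\tag{1}$$
where $F(x,y_0,\dots,y_n)$ is holomorphic near the origin. Formal solutions $\varphi$ are taken without constant term, and we write $\Phi=(\varphi,\sigma\varphi,\dots,\sigma^n\varphi)$.

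The starting point is three theorems on a scalar equation in one variable.

**Theorem 1** (Zhang [20]). *Let $f=qx$, $0<|q|<1$. If $F'_{y_0}(x,\Phi)\ne0$ and no $F'_{y_j}(x,\Phi)$ has smaller order at zero, then $\varphi$ converges.*

**Theorem 2** (Bézivin [4] for polynomial equations, Gontsov and Goryuchkina for analytic ones; see [10]). *Let $f=x^\ell$ and $F\not\equiv0$. Then every formal Taylor series solution converges.*

The third theorem concerns *generalized* power series
$$\varphi=\sum_{k\ge1}c_kx^{\lambda_k},\qquad\lambda_k\in\mathbb C,\quad 0<\operatorname{Re}\lambda_1\le\operatorname{Re}\lambda_2\le\dots\to\infty.\tag{2}$$

**Theorem 3** (Gontsov and Goryuchkina [10, Theorem 7]). *Let the series (2) satisfy (1) with $f=x^\ell$. Suppose that $F'_{y_0}(x,\Phi)$ is nonzero and has exactly one exponent of least real part. Then $\varphi$ converges in small sectors.*

The proof in [10] passes to Taylor series in several variables, after the hypothesis has been used to solve the equation for the unknown. In general this cannot be done. For $d\ge2$ the derivative $F'_{y_0}(x,\Phi)$ vanishes on an arbitrary formal hypersurface, which need not be invariant under $f$. A convergence result for linear Mahler equations in several variables is given in [5, Proposition 3.3].

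The same difficulty arises for the conjugacy equation $y\circ f=g\circ y$. The formal and holomorphic classifications of attracting germs coincide for invertible germs (Poincaré and Dulac) and for $d=1$ (Koenigs and Böttcher). For non-invertible germs with $d\ge2$, the orbit of the critical set rules out a Böttcher theorem [13]. Holomorphic normal forms are known for classes of rigid germs (Favre [9], Ruggiero [19]), and Buff, Epstein and Koch [6] gave a criterion for conjugacy to a nondegenerate homogeneous map. See [1] for a survey. We know of no earlier comparison of the two classifications for general finite germs.

**The main results** are the following.

- Theorem 4 gives a convergence condition for systems (1) with any attracting $f$ in any dimension.
- Theorem 5 says that all formal solutions of all nontrivial scalar equations (1) converge exactly when $f$ is dominant and superattracting.
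- Theorem 6 says that every formal conjugacy between finite attracting germs, or between dominant superattracting germs, converges.
- Theorem 7 removes the hypothesis on $F'_{y_0}$ from Theorem 3.
- Theorem 8 is Artin's approximation theorem for Mahler systems in one variable. Example 2 shows that it fails in two variables.
- Theorem 9 gives the convergence of formal invariant subvarieties of finite superattracting germs, also on singular spaces.

Several tools are borrowed. Subtracting a long Taylor polynomial, and the induction in Lemma 1, go back to Malgrange [14]. Division by a dominant monomial is the method of Grauert [11] and Hironaka. The use of polynomial dependence on a parameter in §3 follows Ilyashenko and Pérez-Marco [17]. The passage from generalized series to Taylor series is taken from [10], and Lemma 2 is a one-variable form of the arguments of Artin and Płoski [3, 18]. Rings like the one in §7 were studied by Chaumat, Chollet and Mouze [7, 16].

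## 2. A condition of convergence for a power series satisfying an equation with an attracting germ

An attracting germ $f$ has an invariant germ of a complex submanifold $W$ tangent to the generalized kernel of $f'(0)$. We call it the *superstable manifold*. Its existence is the strong stable manifold theorem. Explicitly, write $f(u,z)=(\Lambda u+f_1,\Lambda_0z+f_2)$, with $\Lambda$ invertible, $\Lambda_0$ nilpotent of small norm, and $f_1,f_2=O(|x|^2)$. Then $W$ is the graph of the fixed point of the contraction
$$\phi\mapsto\Lambda^{-1}\bigl[\phi(\Lambda_0z+f_2(\phi,z))-f_1(\phi,z)\bigr],$$
which acts on holomorphic maps of a small ball satisfying $|\phi(z)|\le|z|$.

Let $\operatorname{ord}_W$ denote the order of vanishing along $W$. For a matrix it is the least order of an entry.

**Theorem 4.** *Let $f$ be attracting, and let $\varphi$ be a formal solution of a system (1) of $N$ equations in $N$ unknowns. Put $A_j=F'_{y_j}(x,\Phi)$. Suppose that $\det A_0\ne0$ in $\hat{\mathcal O}$ and that*
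$$\operatorname{ord}_W\bigl(\operatorname{adj}(A_0)A_j\bigr)\ge\operatorname{ord}_W\det A_0,\qquad j=1,\dots,n.\tag{3}$$
*Then $\varphi$ converges. In particular, it converges if $\det A_0$ does not vanish identically on $W$.*

**Remark 1.** If $f$ is invertible, then $W=\{0\}$, and for $d=N=1$ we recover Theorem 1. If $f$ is superattracting, then $W=(\mathbb C^d,0)$, and the only hypothesis is $\det A_0\neq0$.

**Proof.** Put $\Delta=\det A_0$, $B_j=\operatorname{adj}(A_0)A_j$ and $\nu=\operatorname{ord}_W\Delta$. Division by $\Delta$ lowers degrees, so a direct induction on the degree is not available. We construct a filtration in which nothing is lost.

*1. Weights.* Choose coordinates $x=(u,z)$, $u=(x_1,\dots,x_e)$, in which $W=\{u=0\}$ and
$$\sigma x_i=\lambda_ix_i+\sum_{j<i}c_{ij}x_j+O(|x|^2).$$
Here $|\lambda_i|<1$, $\lambda_i=0$ for $i>e$, and $\sigma x_i\in(u)$ for $i\le e$.

For $i>e$ give $x_i$ the weight $p_i=2d-i$, so that $d\le p_i<2d$. Let $\beta$ be the least weight of $z^b$ among the monomials $u^az^b$ of $\Delta$ with $|a|=\nu$. For $i\le e$ give $x_i$ the weight $p_i=L:=\beta+2d$. Write $\operatorname{wt}x^\alpha=\sum p_i\alpha_i$, and note that $\operatorname{wt}x^\alpha\ge|\alpha|$.

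The least weight occurring in $\Delta$ is $\kappa=L\nu+\beta$. Since $L>\beta$, the monomials of $\Delta$ of this weight have degree exactly $\nu$ in $u$.

All monomials of $\sigma x_i$ have weight at least $p_i$, and at least $p_i+1$ when $i>e$. Hence, for $j\ge1$, every monomial of $\sigma^j(u^az^b)$ has
$$\deg_u\ge|a|,\qquad \operatorname{wt}\ge\operatorname{wt}(u^az^b)+|b|.\tag{4}$$
The gain $|b|$ can be too small to pay for the division. We therefore put $\omega=2d\beta$ and use the *corrected weight*
$$w(u^az^b)=L|a|+\max(\operatorname{wt}z^b,\omega),\qquad \operatorname{wt}\le w\le\operatorname{wt}+\omega .$$

Let $M=\kappa+2\omega+1$. Let $\bar\Delta$ and $\bar B_j$ be the Taylor polynomials of degree $<M$ of $\Delta$ and $B_j$. The polynomial $\bar\Delta$ contains all terms of $\Delta$ of weight $\kappa$.

*2. Choice of a polyradius.* Take numbers $1/M>\eta_1>\dots>\eta_d>0$ that are linearly independent over $\mathbb Q$, and put $r_i=\varepsilon^{p_i+\eta_i}$. As $\varepsilon\to0$, a single term $cx^\gamma$ of $\bar\Delta$ dominates in the norm $\|\cdot\|_r$, and this term has weight $\kappa$.

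Also $\|\sigma x_i\|_r/r_i\to|\lambda_i|$. Indeed, each monomial of $\sigma x_i$ other than $x_i$ either has weight at least $p_i+1$, or is an $x_j$ with $j<i$ and $p_j=p_i$.

We can thus fix $\varepsilon<1$ and $\theta<1$ such that
$$\bar\Delta=cx^\gamma+E,\qquad\|E\|_r\le\tfrac14|c|r^\gamma,\qquad\|\sigma x_i\|_r\le\theta r_i .$$
Then $\|\sigma v\|_r\le\theta^K\|v\|_r$ for $v\in\mathfrak m^K$.

*3. The linear part.* Let $D$ be the linear operator that sends $x^\alpha$ to $c^{-1}x^{\alpha-\gamma}$ if $x^\gamma$ divides $x^\alpha$, and to $0$ otherwise. Put
$$Tv=-D\Bigl(Ev+\sum_{j=1}^n\bar B_j\,\sigma^jv\Bigr).$$
On vectors with entries in $\mathfrak m^K$ we have $\|Tv\|_r\le(\frac14+C\theta^K)\|v\|_r$, with $C$ independent of $K$. Fix $K\ge M+\kappa+1$ so large that, on such vectors,
$$\|Tv\|_r\le\tfrac12\|v\|_r.\tag{5}$$

We claim that $T$ does not decrease $w$. Apply it to $u^az^b$ times a basis vector. By (3), all monomials of $E$ and $\bar B_j$ have $\deg_u\ge\nu$, whereas $\deg_ux^\gamma=\nu$. So all monomials of the image have $\deg_u\ge|a|$, and hence $w\ge L|a|+\omega$. This proves the claim when $\operatorname{wt}z^b\le\omega$.

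If $\operatorname{wt}z^b>\omega$, then $w(u^az^b)=\operatorname{wt}(u^az^b)$ and $|b|>\beta$. Multiplication by $E$ raises the weight by at least $\kappa$. By (4), $\bar B_j\sigma^j$ raises it by at least $L\nu+|b|\ge\kappa$. The operator $D$ lowers it by $\kappa$, so the claim holds in this case too.

*4. A relation for the tail of the series.* Write $\varphi=P+\xi$, where $\deg P<K$ and the entries of $\xi$ lie in $\mathfrak m^K$. Put $\mathbf P=(P,\dots,\sigma^nP)$ and $\Xi=(\xi,\dots,\sigma^n\xi)$. Consider the holomorphic map
$$H(x,Y)=\bar\Delta Y_0+\sum_{j=1}^n\bar B_jY_j-\operatorname{adj}\bigl(F'_{y_0}(x,\mathbf P)\bigr)F(x,\mathbf P+Y).$$
Since $\mathbf P\equiv\Phi\pmod{\mathfrak m^K}$, its components belong to the ideal
$$(x)^K+(x)^M(Y)+(Y)^2.\tag{6}$$
Substituting $Y=\Xi$ and applying $D$, we get $\xi=T\xi+DH(x,\Xi)$.

Let $\pi_k$ retain the finitely many monomials with $w\le k$. Put $\xi_k=\pi_k\xi$ and $\Xi_k=(\xi_k,\dots,\sigma^n\xi_k)$, so that $\xi_0=0$.

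All monomials of $\Xi-\Xi_{k-1}$ have weight at least $k-\omega$. By (6), $H(x,\Xi)-H(x,\Xi_{k-1})$ is a combination of the entries of $\Xi-\Xi_{k-1}$ with coefficients in $\mathfrak m^M$. Its image under $D$ therefore has weight at least $k-\omega+M-\kappa>k$. Together with step 3, this gives
$$\xi_k=\pi_kT\xi_k+\pi_kDH(x,\Xi_{k-1}).\tag{7}$$

*5. Convergence.* For $0<t\le1$ put
$$|v|_t=\sum|v_\alpha|r^\alpha t^{\operatorname{wt}x^\alpha},\qquad[v]_t=\sum|v_\alpha|r^\alpha t^{w(x^\alpha)} .$$
The first norm is submultiplicative, and
$$t^\omega|v|_t\le[v]_t\le|v|_t,\qquad|x_i|_t\le t,\qquad|\sigma v|_t\le|v|_t,\qquad|Dv|_t\le Ct^{-\kappa}|v|_t .$$
From here on, constants do not depend on $t$ or $k$. Applying (5) and the claim of step 3 to each monomial, we get $[T\xi_k]_t\le\frac12[\xi_k]_t$. By (6), there is $t_0>0$ such that
$$|H(x,Y)|_t\le C(t^K+t^Ms+s^2)\qquad\text{if } t,s\le t_0\text{ and all }|Y_j|_t\le s .$$

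Suppose that $t\le t_0$ and $[\xi_{k-1}]_t\le t^M$. For $Y=\Xi_{k-1}$ we may take $s=t^{M-\omega}\le t$. Then (7) yields
$$[\xi_k]_t\le C_1t^{-\kappa}\bigl(t^K+t^{2M-\omega}+t^{2M-2\omega}\bigr)\le3C_1t^{M+1}.$$
Fix $t\le t_0$ with $3C_1t\le1$. By induction, $[\xi_k]_t\le t^M$ for all $k$. Hence $|\xi|_t<\infty$, and $\varphi$ converges. $\square$

## 3. Germs for which all formal solutions converge

In this section (1) is a scalar equation of any order, and $f$ is an arbitrary germ.

**Theorem 5.**

a) *All formal solutions of all equations (1) with $F\not\equiv0$ converge if and only if $f$ is dominant and superattracting.*

b) *All formal solutions of all equations (1) with $F'_{y_0}(0)\ne0$ converge if and only if $f$ is attracting.*

We use the theorem of Eakin and Harris [8]: *the implication $\sigma v\in\mathcal O\Rightarrow v\in\mathcal O$ holds for all $v\in\hat{\mathcal O}$ if and only if $f$ is dominant.* We also need Malgrange's reduction (compare [10, Corollary 1]).

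**Lemma 1.** *If $\varphi$ satisfies (1) with $F\not\equiv0$, then some $\sigma^j\varphi$ satisfies an equation of the form (1) whose derivative with respect to $y_0$ is nonzero along that solution.*

**Proof.** If $\partial_{y_0}^kF(x,\Phi)\ne0$ for some $k$, take the least such $k$ and replace $F$ by $\partial_{y_0}^{k-1}F$. Otherwise write $F=\sum F_m(x,y_1,\dots,y_n)y_0^m$. Taylor's formula gives
$$m!\,F_m(x,\sigma\varphi,\dots,\sigma^n\varphi)=\sum_k\partial_{y_0}^{m+k}F(x,\Phi)\,(-\varphi)^k/k!=0 .$$
Some $F_m$ is not identically zero. For $n=0$ this is a contradiction. For $n\ge1$ we obtain a nontrivial equation of order $n-1$ for $\sigma\varphi$, and we conclude by induction. $\square$

**Proof of Theorem 5.**

*1. Sufficiency.* In b) this is a case of Theorem 4. In a), Lemma 1 and Theorem 4 show that some $\sigma^j\varphi$ converges. Then $\varphi$ converges by [8].

*2. Necessity in b): bounded iterates.* Assume the convergence property in b), and suppose that $f'(0)$ has an eigenvalue $\lambda$ with $|\lambda|\ge1$. Choose coordinates with $\sigma x_1=\lambda x_1+O(|x|^2)$. Put $a_k=\sigma^kx_1$ and $Q_k=a_0\cdots a_{k-1}$. These germs are nonzero.

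Consider the Banach space of pairs $(t,g)$, where $t\in\mathbb C$ and $g=\sum_{m\ge1}g_mx_1^m$ with $\|g\|=\sum|g_m|<\infty$. The equation $y=g+tx_1\sigma y$ has the formal solution
$$y=\sum_{k\ge0}t^kQ_k\,g(a_k)=\sum_\alpha y_\alpha(t,g)x^\alpha .$$
Each $y_\alpha$ is a polynomial of degree at most $|\alpha|$ in $t$ and finitely many $g_m$.

By assumption, the closed sets $\{|y_\alpha|\le C^{|\alpha|}\text{ for all }\alpha\}$, $C\in\mathbb N$, cover the space. By Baire's theorem one of them contains a ball. A polynomial of degree at most $m$ that is bounded by $A$ on the unit disc is bounded by $A|\zeta|^m$ for $|\zeta|\ge1$. Applying this on complex lines through the centre of the ball, we find $C_1$ with $|y_\alpha(t,g)|\le C_1^{|\alpha|}$ for $|t|\le1$, $\|g\|\le1$.

Take $g=x_1^m$ and use Cauchy's inequality in $t$. It follows that all the series $Q_ka_k^m$, $k\ge0$, $m\ge1$, converge and are bounded by $2^d$ on the polydisc $U$ of radius $1/(2C_1)$. So $a_k=Q_ka_k^2/(Q_ka_k)$ is meromorphic on $U$. Letting $m\to\infty$, we get $|a_k|\le1$ outside the zero set of $Q_ka_k$. Hence every $a_k$ is holomorphic and bounded by 1 on $U$.

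*3. Necessity in b): a divergent solution.* The linear part of $a_k$ is $\lambda^kx_1$, so $|\lambda|=1$. The means $u_m=\frac1m\sum_{k<m}\lambda^{-k}a_k$ are bounded on $U$ and satisfy $\sigma u_m-\lambda u_m=O(1/m)$ near the origin. A subsequence converges to a holomorphic function $u=x_1+O(|x|^2)$ with $\sigma u=\lambda u$.

If $\lambda^n=1$, the divergent series $\sum_{k\ge1}k!\,u^k$ satisfies $y-\sigma^ny=0$. If $\lambda$ is not a root of unity, Baire's theorem gives a point $b$ of the unit circle, different from all $\lambda^k$, with $|b-\lambda^k|<1/k!$ for infinitely many $k$. Then $\sum_{k\ge1}u^k/(b-\lambda^k)$ diverges and satisfies $by-\sigma y=u/(1-u)$. Both cases contradict the assumption.

*4. Necessity in a).* By b), $f$ is attracting. Suppose that an eigenvalue $\lambda$ of largest modulus is nonzero. Then $\sigma-\lambda$ is invertible on $\mathfrak m^k/\mathfrak m^{k+1}$ for $k\ge2$. So $\sigma u=\lambda u$ has a formal solution with nonzero linear part, and this solution converges by assumption. But the series
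$$y=\sum_{k\ge1}\lambda^{-k(k+1)/2}u^k\tag{8}$$
diverges and satisfies $\sigma y=u(1+y)$. Thus $f$ is superattracting.

Finally, if $f$ were not dominant, then by [8] some equation $\sigma y=g$ with $g\in\mathcal O$ would have a divergent solution. $\square$

## 4. Convergence of formal conjugacies

**Theorem 6.** *Let $f$ be an attracting germ such that $\det f'$ does not vanish identically on the superstable manifold. This holds if $f$ is finite, and also if $f$ is dominant and superattracting. Let $g$ be a holomorphic germ and $h$ an invertible formal map with $h\circ f=g\circ h$. Then $h$ converges.*

**Proof.** The map $h$ solves the system $g(y)-\sigma y=0$, for which $A_0=g'(h)$. By the chain rule, $g'(h)\,h'=(h'\circ f)\,f'$. Since $\det h'$ is a unit, $\det A_0$ is a unit times $\det f'$. So Theorem 4 applies.

It remains to check the two particular cases. If $f$ is superattracting, then $W$ is the whole space. If $f$ is finite, then $f|_W$ is finite, and hence dominant. Along $W$ the matrix $f'$ is block triangular, with an invertible normal block. Thus the restriction of $\det f'$ to $W$ is a unit times the Jacobian of $f|_W$. $\square$

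**Corollary 1.** *For $f$ as in Theorem 6 and any holomorphic germ $g$, the following are equivalent:*

i) *$f$ and $g$ are holomorphically conjugate;*

ii) *they are formally conjugate;*

iii) *their $k$-jets are conjugate for every $k$.*

**Proof.** Only the implication from iii) to ii) remains. Formal conjugacy is a countable system of polynomial equations in the coefficients of $h$ and in $1/\det h'(0)$. By iii), every finite subsystem is solvable, so all the equations lie in a maximal ideal. Its residue field has at most countable dimension over $\mathbb C$, and so equals $\mathbb C$. $\square$

For instance, the formal classification of superattracting germs of order two in $\mathbb C^2$ by Abate and Raissy [2] is also their holomorphic classification in the dominant case. We do not claim that the formal normal forms themselves converge.

**Example 1.** Dominance alone is not enough in Theorem 6. This is shown by germs familiar from the theory of Kato surfaces (compare [9]). Let $0<|\lambda|<1$,
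$$f(u,z)=(\lambda u,\,uz),\qquad g(u,z)=(\lambda u,\,u+uz).$$
Here $\det f'=\lambda u$ vanishes on $W=\{u=0\}$. With $y$ given by (8), the map $h=(u,z+y(u))$ is a formal conjugacy. A holomorphic conjugacy would send $\{z=0\}$ to a convergent $g$-invariant graph $z=y(u)$. Invariance means $y(\lambda u)=u(1+y(u))$, and the only formal solution of this equation is (8).

## 5. Convergence of a generalized power series satisfying a Mahler equation

Here $x$ is a single variable, and $\mu x^\lambda=x^{\ell\lambda}$.

**Theorem 7.** *Let the series (2) satisfy $F(x,y,\mu y,\dots,\mu^ny)=0$, where $F\not\equiv0$. Then*
$$\varphi=\psi(x^{\rho_1},\dots,x^{\rho_\tau}),$$
*where $\psi$ is a convergent Taylor series and the $\rho_i$ are linearly independent over $\mathbb Z$ and have positive real parts. In particular, $\varphi$ converges absolutely and uniformly in every sector of bounded opening and sufficiently small radius.*

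This includes Example 6 of [10], to which Theorem 3 does not apply.

**Proof.** The proof of Lemma 1 is valid for generalized series, and the assertions for $\varphi$ and for $\mu^j\varphi$ are equivalent. So we may assume that $A=F'_{y_0}(x,\Phi)\ne0$.

*1. A relation between the exponents.* Let $\nu\ge0$ be the least real part of an exponent of $A$. Let $A^0$ be the finite sum of the terms of $A$ whose exponents have real part $\nu$. Write $\varphi=P+\xi$, where $P$ consists of the terms with $\operatorname{Re}\lambda_k\le\nu$. Let $\Gamma_0$ be the additive monoid generated by 1 and the exponents of $P$.

Expand $F$ in the variables $y_j$ at the point $(P,\dots,\mu^nP)$. All coefficients have exponents in $\Gamma_0$, and the coefficient of $\xi$ differs from $A^0$ by terms whose exponents have real part $>\nu$. Hence the exponents of $A^0$ lie in $\Gamma_0$, and each exponent of $A^0\xi$ has one of the forms
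$$\gamma;\qquad\gamma+\lambda'\quad(\operatorname{Re}\gamma>\nu);\qquad\gamma+\lambda_1'+\dots+\lambda_m'\quad(m\ge2).\tag{9}$$
Here $\gamma\in\Gamma_0$, and $\lambda',\lambda_i'$ are exponents of $\xi$. An exponent $\ell^j\lambda'$ of $\mu^j\xi$ counts as $\ell^j$ summands.

For $s>\nu$, let $\xi_s$ be the sum of the terms of $\xi$ whose exponents have real part $s$. The exponents of $A^0\xi_s$ have real part $s+\nu$. So in their representations (9), all the $\lambda'$ and $\lambda'_i$ have real part less than $s$.

*2. The exponents lie in a cone.* Let $G\cong\mathbb Z^\tau$ be the group generated by $\Gamma_0$. Fix a norm on $V=G\otimes\mathbb R$ and extend $\operatorname{Re}$ to a linear form on $V$. Fix an exponent $\alpha$ of $A^0$, and consider the closed convex cone
$$\mathcal C=\{v\in V:\|v\|\le C\operatorname{Re}v\}.$$
For large $C$ it contains $\Gamma_0$, and also those elements $\gamma-\alpha$ and $\gamma-2\alpha$, $\gamma\in\Gamma_0$, that have positive real part. This is because $\|\gamma\|=O(\operatorname{Re}\gamma)$ on $\Gamma_0$, and only finitely many $\gamma$ have real part below a given bound.

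We prove by induction on $s$ that every exponent $\lambda$ of $\xi_s$ lies in $G\cap(\alpha+\mathcal C)$. By the induction hypothesis, the exponents of $A^0\xi_s$ lie in $G$. They also lie in $2\alpha+\mathcal C$, since subtracting $2\alpha$ from the expressions (9) gives
$$\gamma-2\alpha,\qquad(\gamma-\alpha)+(\lambda'-\alpha),\qquad\gamma+(m-2)\alpha+\sum_i(\lambda'_i-\alpha),$$
and the first of these has real part $s-\nu>0$.

The part of $\xi_s$ with exponents outside $G$ is annihilated by $A^0$, so it is zero. Thus $A^0$ and $\xi_s$ are Laurent polynomials with exponents in $G$. The Newton polytope of a product is the sum of the Newton polytopes of the factors. So $\lambda+\alpha$ lies in the convex hull of the exponents of $A^0\xi_s$, and hence in $2\alpha+\mathcal C$. This completes the induction.

Since $\alpha\in\mathcal C$, the number 1 and all exponents of $\varphi$ lie in $G\cap\mathcal C$.

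*3. Passage to a Taylor series.* The linear forms that are positive on $\mathcal C\setminus\{0\}$ form an open set containing $\operatorname{Re}$. In this set choose a rational basis $l_1,\dots,l_\tau$ of $V^*$ such that $\operatorname{Re}=\sum b_il_i$ with all $b_i>0$. Rescale the $l_i$ so that they take integer values on $G$.

The dual basis $\rho_1,\dots,\rho_\tau$ lies in $G\otimes\mathbb Q\subset\mathbb C$, and $\operatorname{Re}\rho_i>0$. Each $\lambda\in G\cap\mathcal C$ equals $\sum l_i(\lambda)\rho_i$, with nonnegative integer coefficients.

Put $X_i=x^{\rho_i}$. Then $x$ is a nonconstant monomial $X^{\mathbf e}$, and $\varphi$ is a formal Taylor series $\psi(X)$. It satisfies the nontrivial equation $F(X^{\mathbf e},\psi,\mu\psi,\dots,\mu^n\psi)=0$ in $\tau$ variables. By Theorem 5 a), $\psi$ converges. Finally, $x^{\rho_i}\to0$ as $x\to0$ with bounded argument. $\square$

## 6. Approximation of formal solutions of Mahler systems

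An underdetermined system has divergent solutions for trivial reasons. The natural question for systems is therefore approximation.

**Theorem 8.** *Let $d=1$, and let $\varphi$ be a formal solution of an analytic system $F(x,y,\mu y,\dots,\mu^ny)=0$ with any number of equations and unknowns. Then for every $c\in\mathbb N$ there is a convergent solution congruent to $\varphi$ modulo $x^c$.*

In the proof, a *tuple* is a tuple of elements of $x\mathbb C[[x]]$. A *relation* for a tuple $\hat t$ is an equation $G(x,\hat t)=0$ with $G\not\equiv0$ convergent.

**Lemma 2.** *If an $s$-tuple $\hat t$ satisfies a relation, then $\hat t=T(x,t^*)$ for an $(s-1)$-tuple $t^*$ and a convergent map $T$ with $T(0)=0$.*

**Proof.** By Taylor's formula, not all $t$-derivatives of $G$ vanish at $\hat t$. Replacing $G$ by a derivative, we may assume that $G(x,\hat t)=0$ and that the gradient $G'_t(x,\hat t)$ has finite order $\nu$.

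Take $k>\nu$ and write $\hat t=t_0+x^k\hat v$, where $\deg t_0\le k$ and $\hat v$ is a tuple. Expansion at $\hat t$ gives
$$G(x,t_0+x^kv)=x^kG'_t(x,\hat t)(v-\hat v)+O(x^{2k})=x^{k+\nu}\tilde G(x,v).$$
Here $\tilde G$ is convergent, $\tilde G(0,v)$ is a nonzero linear form, and $\tilde G(x,\hat v)=0$. By the implicit function theorem, one component of $\hat v$ is a convergent function of $x$ and the other components. $\square$

**Proof of Theorem 8.** Adding the unknowns $\mu^jy$, we may assume that $n=1$. We use induction on the number $N$ of unknowns. For $N=0$ there is nothing to prove.

*1. Parametrization.* Apply Lemma 2 repeatedly, starting from $(\varphi,\mu\varphi)$. We get convergent maps $Y,Z$ and a possibly empty tuple $\hat t$, satisfying no relation, such that
$$\varphi=Y(x,\hat t),\qquad\mu\varphi=Z(x,\hat t).$$
Then $F(x,Y(x,t),Z(x,t))\equiv0$. Moreover, the generic rank $r$ of $\partial Z/\partial t$ equals its rank at $\hat t$ over $\mathbb C((x))$.

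Renumber so that $\det(\partial Z_I/\partial t_I)(x,\hat t)$ has finite order $\nu$. The subscript $I$ denotes the first $r$ components, and $t=(t_I,t_{II})$. If $r=0$, put $\nu=0$.

Take $m>\max(c,2\nu)$ and $k=\ell m$. Write $\varphi=p+x^m\hat\eta$ and $\hat t=t_0+x^k\hat v$, where $\deg p\le m$, $\deg t_0\le k$, and $\hat\eta,\hat v$ are tuples. Then $\mu\varphi=\mu p+x^k\mu\hat\eta$.

*2. New coordinates.* The determinant of $S=(\partial Z_I/\partial t_I)(x,t_0)$ has order $\nu$. So the substitution
$$t=t_0+x^k(S^{-1}v_I,\ v_{II})$$
is holomorphic, and $t\equiv t_0\pmod{x^{k-\nu}}$. We have $Z(x,t_0)\equiv\mu p\pmod{x^{k+1}}$ and $2(k-\nu)>k$. Taylor's formula therefore gives
$$Z_I(x,t)=\mu p_I+x^k\zeta,\qquad\zeta=v_I+Cv_{II}+O(x),\tag{10}$$
with a constant matrix $C$.

Thus $(x,\zeta,v_{II})$ are local coordinates, and $t=t(x,\zeta,v_{II})$ is holomorphic. The tuple $\hat t$ corresponds to $\zeta=\mu\hat\eta_I$ and $v_{II}=\hat v_{II}$.

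*3. The case $r=N$.* Since $k-\nu>m$, we have $Y(x,t(x,\zeta,0))=p+x^{m+1}H(x,\zeta)$ with $H$ holomorphic. The system $\eta=xH(x,\mu\eta)$ determines a formal solution recursively, and this solution converges by Theorem 4.

Put $y=p+x^m\eta$. By (10), $(y,\mu y)$ is the value of $(Y,Z)$ at $t(x,\mu\eta,0)$. So $y$ is the required solution.

*4. The case $r<N$.* The Jacobian matrix of $Z$ with respect to $(\zeta,v_{II})$ has rank at most $r$, and its first $r$ rows are $(x^k\,\mathrm{Id},\,0)$. Hence the last component of $Z$ is a function $H(x,\zeta)$ that does not depend on $v_{II}$. This gives
$$\mu p_N+x^k\mu\hat\eta_N-H(x,\mu\hat\eta_I)=0,$$
which is a relation $G(x,\mu\hat\eta)=0$.

Write $G(x,v)=\sum_{i=0}^{\ell-1}x^iG_i(x^\ell,v)$. Then $\sum_ix^i\mu\bigl(G_i(x,\hat\eta)\bigr)=0$. Separating the exponents modulo $\ell$, we get $G_i(x,\hat\eta)=0$ for all $i$. So $\hat\eta$ satisfies a relation.

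By Lemma 2, $\varphi=T(x,\varphi^*)$ for a convergent map $T$ and an $(N-1)$-tuple $\varphi^*$. This tuple solves the system
$$F\bigl(x,\,T(x,y^*),\,T(x^\ell,\mu y^*)\bigr)=0.$$
By induction, this system has a convergent solution $y^*\equiv\varphi^*\pmod{x^c}$. Take $y=T(x,y^*)$. $\square$

**Example 2.** *In two variables there is a linear Mahler system with convergent coefficients whose only formal solution diverges.*

For $n\ge1$ not divisible by $\ell$, put
$$P_n=n!\prod_{k=0}^{n-1}\bigl(x_2-2^{-\ell^k}x_1\bigr),$$
and let
$$\varphi=\sum_{\ell\nmid n}\sum_{k\ge0}\mu^kP_n,\qquad g(x_1)=\varphi(x_1,x_1/2).$$
The series $\varphi$ diverges, because it contains the terms $n!\,x_2^n$. The coefficient of $x_1^{n\ell^k}$ in $g$ is $P_n(1,2^{-\ell^k})$. It vanishes for $k<n$, and for $k\ge n$ its modulus is at most $n!\le2^{n\ell^k}$. So $g$ converges.

Consider the following system in the unknowns $y$, $v_{ab}$, $w$, where constant terms are allowed:
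$$y-\mu y=\sum_{0\le a,b<\ell,\ \ell\nmid a+b}x_1^ax_2^b\,\mu v_{ab},\qquad y=g+(2x_2-x_1)w .$$
The unknowns $v_{ab}$ and $w$ are determined by $y$, and the second equation forces $y(0)=0$.

The first equation says exactly that $y-\mu y$ has no terms of degree divisible by $\ell$. That is, $y=\sum_{\ell\nmid n}\sum_k\mu^kQ_n$, with $Q_n$ homogeneous of degree $n$. The second equation then says that $Q_n(1,2^{-\ell^k})=P_n(1,2^{-\ell^k})$ for all $k$, which means $Q_n=P_n$. So the system has exactly one formal solution, and in it $y=\varphi$.

Adding unused variables shows that Theorem 8 fails for every $d\ge2$.

## 7. Functional equations of a more general form: invariant subvarieties

The invariance of a graph under $f$ is an equation in which the unknown also occurs inside its own argument. The next theorem treats such equations and allows singularities. An endomorphism of an analytic germ is called superattracting if its tangent map is nilpotent.

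**Theorem 9.** *Let $f$ be a finite superattracting endomorphism of a germ $(X,0)$ of a complex analytic space. Then every prime ideal $P\subset\hat{\mathcal O}_X$ with $\sigma P\subset P$ is generated by convergent series.*

Order the monomials by degree and then lexicographically. The smallest monomial of a series is called *initial*, and $\operatorname{in}(P)$ is the ideal generated by the initial monomials of the elements of $P$.

We recall formal Hironaka division. Let $g_1,\dots,g_l$ have initial terms $x^{\alpha_i}$. Then every $v\in\hat{\mathcal O}$ has a unique expression
$$v=\sum q_ig_i+h\tag{11}$$
in which no monomial of $q_ix^{\alpha_i}$ is divisible by $x^{\alpha_j}$ with $j<i$, and no monomial of $h$ is divisible by any $x^{\alpha_j}$.

In this section $|v|_k$ denotes the sum of the moduli of the coefficients of $v$ of degree $k$. Let $R:[0,\infty)\to[1,\infty)$ be nondecreasing. Let $\mathcal A_s$ be the set of series satisfying $|v|_k\le C^{k+1}R(sk)^{sk}$ for some $C$ and all $k$. Put $\mathcal A=\bigcup_{0<s<1}\mathcal A_s$.

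**Lemma 3.** *The set $\mathcal A$ is a ring containing $\mathcal O$. If $v$ and the $g_i$ in (11) belong to $\mathcal A$, then so do $h$ and the $q_i$. For every prime ideal $Q\subset\mathcal A$, the ideal $Q\hat{\mathcal O}$ is prime.*

The lemma is proved in §7.1.

**Proof of Theorem 9.** Embed $X$ in $\mathbb C^d$, with ideal $I_X$. After passing to an iterate, we can extend $f$ to a germ of $(\mathbb C^d,0)$ with zero linear part. Regard $P$ as an ideal of $\hat{\mathcal O}$, which we may assume nonzero.

Let $I\subset P$ be the ideal generated by $I_X$ and $\sigma P$. Since $f$ is finite on $X$, the ring $\hat{\mathcal O}/I$ is finite over $\hat{\mathcal O}/P$ by means of $\sigma$. Hence $\dim\hat{\mathcal O}/I\le\dim\hat{\mathcal O}/P$, and $P$ is a minimal prime over $I$.

Let $x^{\alpha_i}$ be the minimal generators of $\operatorname{in}(P)$. Let $h_i$ be the unique series congruent to $x^{\alpha_i}$ modulo $P$ that has no monomial in $\operatorname{in}(P)$. The series $g_i=x^{\alpha_i}-h_i$ generate $P$. Define $\mathcal A$ by means of their own growth:
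$$R(t)=\max\bigl(\{1\}\cup\{|g_i|_k^{1/k}:\ 1\le k\le t,\ \text{all } i\}\bigr).$$

Only the terms of $g_i$ of degree at most $k/2$ contribute to $|\sigma g_i|_k$. Choose a scalar radius $r>0$ with $\|\sigma x_j\|_r\le1$ for all $j$. Then
$$|\sigma g_i|_k\le k\,r^{-k}R(k/2)^{k/2}.$$
So $\sigma g_i\in\mathcal A$, and $I$ is generated by elements of $\mathcal A$.

Put $Q=P\cap\mathcal A$. By Lemma 3, $Q\hat{\mathcal O}$ is a prime ideal between $I$ and $P$, so it equals $P$. Thus $Q$ is $\mathfrak m$-adically dense in $P$, and it contains elements with initial terms $x^{\alpha_i}$. Dividing $x^{\alpha_i}$ by these elements leaves the remainder $h_i$. By Lemma 3, $g_i\in\mathcal A$.

Consequently $R(k)\le C^2R(k)^s$ for all $k$, with some $C\ge1$ and $s<1$. So $R$ is bounded, and the $g_i$ converge. $\square$

**Corollary 2.** *Let $f$ and $g$ be finite superattracting endomorphisms of analytic germs $X$ and $Y$, with $X$ reduced and irreducible. Then every formal map $h:X\to Y$ with $h\circ f=g\circ h$ converges.*

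**Proof.** The ring $\hat{\mathcal O}_X$ is a domain, so the ideal of the graph of $h$ is prime. It is invariant under $f\times g$. By Theorem 9 it defines an analytic germ $Z\subset X\times Y$. The projection $Z\to X$ induces an isomorphism of completed local rings, so it is an isomorphism. $\square$

**Example 3.** Theorem 9 does not extend to all finite attracting germs. For $0<\lambda<1$, the germ $(\lambda u,\ u+uz+z^2)$ has the formal invariant curve $z=y(u)$, where $y(\lambda u)=u(1+y)+y^2$. The coefficients of $y$ are at least those of (8), so this curve diverges.

### 7.1. The proof of Lemma 3

*1. Estimates for truncations.* Since $R$ is nondecreasing, the $\mathcal A_s$ form an increasing family of rings containing $\mathcal O$. A shift of the index $k$ by a constant is absorbed by increasing $s$. So $\mathcal A$ is closed under partial derivatives and under exact division by monomials.

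Let $s<s'<1$, and put $t_k=\varepsilon R(s'k)^{-s'}$. For $v\in\mathcal A_s$, a fixed $m\ge0$ and small $\varepsilon$, we have
$$\sum_{m<j\le k}|v|_j\,t_k^{\,j-m}\le C\varepsilon,\tag{12}$$
with $C$ independent of $k$ and $\varepsilon$. Indeed, $sj\le s'(j-m)$ for all but finitely many $j$, and for these $j$ the summand is at most $C_0^{j+1}\varepsilon^{j-m}$. Each of the other summands is at most $|v|_j\,\varepsilon$.

*2. Division.* Let $v,g_i\in\mathcal A_s$. In (11) put $v^*=\sum q_ix^{\alpha_i}+h$. This sum distributes the monomials of $v^*$ among disjoint classes. So $Ev^*=\sum q_i(g_i-x^{\alpha_i})$ defines a linear operator $E$ that does not lower degrees, and $v=v^*+Ev^*$.

Choose a polyradius $r_1\ll\dots\ll r_d\le1$ adapted to the lexicographic order. We require that, in the lowest homogeneous part of each $g_i$, the terms other than $x^{\alpha_i}$ have total norm at most $r^{\alpha_i}/4$.

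By (12), for small $\varepsilon$ and all $k$, the operator $E$ has norm at most $1/2$ on $\hat{\mathcal O}/\mathfrak m^{k+1}$ equipped with $\|\cdot\|_{t_kr}$. Also by (12), the norms of $v$ in these spaces are bounded independently of $k$. Hence so are those of $v^*$, and
$$|v^*|_k\le C\,(t_k\min_i r_i)^{-k}.$$
Thus $v^*\in\mathcal A_{s'}$, which gives $h,q_i\in\mathcal A$.

*3. The ring is regular and Henselian.* By step 2, an ideal of $\mathcal A$ is generated by any finite set of its elements whose initial monomials generate its initial ideal. So $\mathcal A$ is Noetherian. Division of 1 by a series with nonzero constant term shows that $\mathcal A$ is local. Division by the monomials of degree $k$ gives $\mathcal A\cap\mathfrak m^k=(x)^k\mathcal A$. So the completion of $\mathcal A$ is $\hat{\mathcal O}$, and $\mathcal A$ is regular of dimension $d$.

To lift simple roots, it suffices to solve $Y=b_0+b_2Y^2+\dots+b_lY^l$ with $b_i\in\mathcal A_s$ and $b_0(0)=0$. In $\hat{\mathcal O}/\mathfrak m^{k+1}$, with the norm of scalar radius $t_k$, estimate (12) gives $\|b_0\|\le C\varepsilon$ and $\|b_i\|\le C$.

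For small $\varepsilon$, independent of $k$, the iteration starting at $Y=0$ stays in the ball of radius $2C\varepsilon\le1$. It stabilizes at the truncation of the formal root. This root therefore satisfies $|Y|_k\le t_k^{-k}$ and belongs to $\mathcal A$. So $\mathcal A$ is Henselian.

*4. Prime ideals.* We use two standard results.

- A regular local $\mathbb C$-algebra of dimension $d$ with residue field $\mathbb C$ is excellent if it has $\mathbb C$-derivations $\partial_1,\dots,\partial_d$ and elements $x_1,\dots,x_d$ with $\partial_ix_j=\delta_{ij}$ [15, Theorem 102].
- The completion of an excellent Henselian local domain is a domain [12, 18.9.2].

The first applies to $\mathcal A$. The second then applies to $\mathcal A/Q$, whose completion is $\hat{\mathcal O}/Q\hat{\mathcal O}$. $\square$
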